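# An Oracle with an Infinite Polynomial Hierarchy, but no Gap between Cook and Karp Completeness

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct an oracle relative to which the polynomial hierarchy is infinite, but every Turing-complete set for NP is many-one complete. Relative to a second oracle, $\mathrm P\neq\mathrm{NP}=\mathrm{PSPACE}$, and polynomial-time Turing and many-one reducibility coincide on all of NP. Hence the 1975 conjecture of Ladner, Lynch, and Selman, that $\mathrm P\ne\mathrm{NP}$ separates these reducibilities on NP, fails relative to an oracle.

Moreover, we prove without oracles that the two reducibilities differ on NP unless $\mathrm{NP}\subseteq\mathrm{coNP/poly}$. So a non-collapsing hierarchy separates the reducibilities, while no relativizable proof derives from it a separation of the completeness notions.

## 1 Introduction

Cook [Coo71] defined NP-completeness by Turing reductions, and Karp [Kar72] by many-one reductions. We study the following two hypotheses, which say that this choice matters. A set is *nontrivial* if it is neither $\emptyset$ nor $\Sigma^*$.

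| Hypothesis | Statement |
|---|---|
| $\mathsf{RED}$ | There are nontrivial $A,B\in\mathrm{NP}$ with $A\le^p_T B$ and $A\not\le^p_m B$. |
| $\mathsf{COMP}$ | Some nontrivial set is $\le^p_T$-complete, but not $\le^p_m$-complete for NP. |

Clearly $\mathsf{COMP}\Rightarrow\mathsf{RED}\Rightarrow\mathrm P\ne\mathrm{NP}$, so the question is which assumptions imply them.

**Reducibilities on NP.** Ladner, Lynch, and Selman [LLS75] separated the reducibilities in exponential time and conjectured that $\mathrm P\neq\mathrm{NP}$ implies $\mathsf{RED}$. Selman [Sel79] derived $\mathsf{RED}$ from $\mathrm E\ne\mathrm{NE}$, that is, from a tally set in $\mathrm{NP}\setminus\mathrm P$. The conjecture itself is open.

**Completeness notions.** The question of whether $\mathsf{COMP}$ holds also goes back to [LLS75]. Watanabe [Wat87] proved its analog for exponential time. Lutz and Mayordomo [LM96] derived $\mathsf{COMP}$ from the hypothesis that NP does not have p-measure zero, and they pointed out that it is not known to follow from $\mathrm P\ne\mathrm{NP}$ or other traditional hypotheses. Further sufficient conditions use almost-everywhere hardness [AB00, PS02, PS04], one-way permutations together with a separation of triple-exponential classes [GHP10], or very hard double-exponential search problems [MPV14].

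**Oracles.** The closest oracle result we know is by Fenner, Fortnow, and Kurtz [FFK96], who make all many-one complete sets for NP isomorphic. It does not address sets that are only Turing-complete. To our knowledge, no oracle was known relative to which $\mathrm P\ne\mathrm{NP}$ and one of $\mathsf{COMP}$, $\mathsf{RED}$ fails.

### Our Contribution

**1. Oracle with an infinite PH, but $\neg\mathsf{COMP}$.** Relative to our oracle $\Phi$, the polynomial hierarchy is infinite and every Cook-complete set for NP is Karp-complete (Theorem 21).

**2. Oracle with $\mathrm P\neq\mathrm{NP}=\mathrm{PSPACE}$, but $\neg\mathsf{RED}$.** Relative to our oracle $\Psi$, the conjecture of Ladner, Lynch, and Selman is false, even though NP requires circuits of size $2^{n^\varepsilon}$ (Theorem 22).

**3. $\mathsf{RED}$ holds unless PH collapses.** We prove that $\mathrm{NP}\not\subseteq\mathrm{coNP/poly}$ implies $\mathsf{RED}$ (Theorem 20). The proof relativizes, so the two oracles cannot be merged. Together, the results determine what relativizable proofs obtain from the two standard assumptions:

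| Assumption | implies $\mathsf{RED}$? | implies $\mathsf{COMP}$? |
|---|---|---|
| $\mathrm P\ne\mathrm{NP}$ | not relative to $\Psi$ | not relative to $\Psi$ |
| PH is infinite | yes | not relative to $\Phi$ |

**4. Origin of the methods.** Our starting point is the oracle of Dingel, Egidy, and Glaßer [DEG24], relative to which $\mathrm{NP}=\mathrm{PSPACE}$ and UP has no complete sets. They encode a fact by one of exponentially many code words and pick a word that a given computation does not notice. If every word is noticed, they find two words whose accepting paths avoid each other.

For $\Phi$ we extend the second alternative from two words to exponentially many. This turns one query of a Turing reduction into a many-one reduction. For $\Psi$ we extend the first alternative. The code words become instances of the target set, chosen so that small circuits learn nothing new from them.

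Several other ingredients are borrowed. Lemma 4 is a one-sided switching lemma [Hås86], proved by Razborov's encoding method [Raz95]. Making NP-queries constant by random restrictions before writing answers into an oracle appears in [Imp11, HN21]. Lemma 5 is the minimax argument of [LY94, Imp95], and Claim 17 uses presampling [Unr07, CDGS18]. Theorem 20 combines looking back [Lad75] with the compression argument of Fortnow and Santhanam [FS11], which [GHP10] applied to length-increasing reductions.

## 2 Preliminaries

### 2.1 Basic Definitions and Notations

**Words and reductions.** Let $\Sigma=\{0,1\}$. As in [DEG24], $\langle\cdot\rangle$ is an injective, efficiently computable and invertible encoding of tuples with $|\langle u_1,\dots,u_k\rangle|=2(|u_1|+\dots+|u_k|+k)+1$. Relative to an oracle, all reductions and circuits may query the oracle. For space-bounded machines, queries count towards the space bound.

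**Machines.** Let $(M_e,N_e)_{e\geq1}$ be a standard enumeration of pairs of polynomial-time machines. Here $M_e$ is deterministic with two oracles, and $N_e$ is nondeterministic with one oracle. Both have descriptions of length $O(e)$ and run for at most $p_e(n)=n^e+e$ steps. Define
$$B_e^O=L(N_e^O),\qquad A_e^O=L\big(M_e^{O,\,B_e^O}\big).$$
Then $B\in\mathrm{NP}^O$ and $A\le_T^{p,O}B$ if and only if $(A,B)=(A_e^O,B_e^O)$ for some $e$.

Padded universal machines give sets $K^O=L(N_0^O)$ and $\widehat K^O$ that are many-one complete for $\mathrm{NP}^O$ and $\mathrm{PSPACE}^O$, respectively, for every $O$. On input $x$, both machines only query words of length at most $|x|$. On each path, $N_0$ makes at most $|x|$ queries and $|x|$ binary guesses.

**Circuits.** The size of a circuit is its number of wires. For large $\sigma$ there are at most $2^{\sigma^2}$ oracle circuits of size at most $\sigma$. The *width* of a DNF is the maximal number of literals in a term, and no term contains a variable twice. We identify an assignment with its set of true variables.

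Let $\mathrm{Sip}_{d,N}$ be the read-once formula with $d$ alternating levels of OR and AND gates, an OR at the top, and fan-in $N$ everywhere. It contains Håstad's depth-$d$ Sipser function or its dual as a restriction, which gives the following form of his theorem.

**Theorem 1 ([Hås86]).** *For every $d\geq3$ there is $\varepsilon>0$ such that for all large $N$, every unbounded fan-in AND/OR circuit of depth $d-1$ over literals that computes $\mathrm{Sip}_{d,N}$ has size at least $2^{N^\varepsilon}$.*

### 2.2 Notions for the Oracle Constructions

**Stages.** Let $n_s=2^{2^s}$, so $n_{s+1}=n_s^2$. The *stages* are the integers $s\ge100$. For $e\geq 1$, a stage $s$ is an *$e$-stage* if $s/2^e$ is an odd integer and $s\ge4e+4$. In this case let $\ell_s=n_{s-2e-2}$. A stage $s=5^j$ is a *PH-stage*, and we let $\ell_s=n_{s/5}$. Stages of these two kinds are *active*. They have the following properties.

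- **M1.** For every $e$-stage, $p_e(p_e(\ell_s^2))<n_s$ and $\ell_s\ge n_{s/2}$.
  (Meaning: on inputs of length at most $\ell_s^2$, the machine $M_e$ and its calls to $N_e$ each take fewer than $n_s$ steps.)
- **M2.** For every active stage, $\ell_s^2\le n_s$ and $2^{\ell_s/4}\ge n_s^{20}$.
  (Meaning: there are far more words of length $\ell_s$ than these machines can query.)

For M1, note that $p_e(n)\le n^{e+1}$ for $n\ge2$, and that $n_s=\ell_s^{4^{e+1}}$. For M2, note that $\ell_s\ge 2^{2^{s/5}}\ge80\cdot2^s$.

**Tables.** A stage $s$ *stores* a function $g\colon\Sigma^{\le\ell_s/4}\to\Sigma^{\le n_s}$ if the oracle contains $\langle0^{n_s},x,y\rangle$ exactly when $g(x)$ is defined and $y$ is a prefix of $g(x)$. These *table words* are longer than $n_s$. We say that the stage *reduces $A$ to $B$* if, in addition, $x\in A\Leftrightarrow g(x)\in B$ for all $x\in\Sigma^{\le\ell_s/4}$.

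**Lemma 2.** *Fix $e$ and an oracle $O$. If all but finitely many $e$-stages reduce $A$ to $B$, then $A\le_m^{p,O}B$.*

*Proof.* On input $x$, take the first non-exceptional $e$-stage $s$ with $|x|\le\ell_s/4$ and read $g(x)$ by prefix search. For almost all $x$, the preceding $e$-stage $s'=s-2^{e+1}$ satisfies $\ell_{s'}<4|x|$. As $n_s$ is a fixed power of $\ell_{s'}$, the running time is polynomial. ∎

**Tools for $\Phi$.**

**Definition 3 (Variables and test languages).** The *variables* of an active stage $s$ are the words $\langle0^s,r,v,w\rangle$ with $r,v,w\in\Sigma^{\ell_s}$. Those with the same $r$ form the *group* $G_r$. Those with the same $r$ and $v$ form a *cell*. For an oracle $O$ and $d\ge1$ let
$$Z^O=\{\langle0^s,r\rangle\mid\exists v,w\in\Sigma^{|r|}\colon\langle0^s,r,v,w\rangle\in O\},$$
$$L_d^O=\{\langle0^s,r\rangle\mid\exists v_1\forall v_2\cdots \mathsf Qv_d\in\Sigma^{\lfloor|r|/d\rfloor}\ \exists w\in\Sigma^{|r|}\colon\langle0^s,r,v,w\rangle\in O\},$$
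where in the second line $v$ is $v_1\cdots v_d$, padded with zeros to length $|r|$.

We have $Z^O\in\mathrm{NP}^O$ and $L_d^O\in\mathrm{PH}^O$. The variables of stage $s$ are longer than $\ell_s$ and have length at most $\ell_s^2$.

Let $\varphi$ be a DNF and $X$ a set of variables. A set $Q\subseteq X$ is an *anchor* if $\varphi$ has the same value on all assignments $\beta$ with $Q\subseteq\beta\subseteq X$.

**Lemma 4.** *Let $\varphi$ have width at most $\omega$, and let $X$ contain each variable independently with probability $q\in(0,1)$. The probability that there is no anchor of size at most $k\omega$ is at most $(\omega q/(1-q))^k$.*

*Proof.* Order the terms and let $Q_0=\emptyset$. In round $j=1,\dots,k$, let $T_j$ be the first term whose positive variables lie in $X$ and whose negative variables avoid $Q_{j-1}$. If there is none, then $Q_{j-1}$ is an anchor with value 0. Otherwise obtain $Q_j$ from $Q_{j-1}$ by adding the variables of $T_j$ that lie in $X$. If no negative variable of $T_j$ lies in $X$, then $Q_j$ is an anchor with value 1. Otherwise let $b_j$ be the first such variable.

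If $X$ has no anchor of size at most $k\omega$, then $b_1,\dots,b_k$ are all defined. Since $b_j\in X\setminus Q_{j-1}$, the variable $b_j$ does not occur in $T_1,\dots,T_{j-1}$. We show that $X$ is determined by $X'=X\setminus\{b_1,\dots,b_k\}$ and the position of each $b_j$ in $T_j$.

Suppose $T_i$ and $b_i$ are known for all $i<j$. Then we know $X_j=X\setminus\{b_j,\dots,b_k\}$. We also know $Q_{j-1}$, which consists of the elements of $X_j$ that occur in $T_1,\dots,T_{j-1}$. The positive variables of $T_j$ lie in $X_j\subseteq X$. Hence $T_j$ is the first term whose positive variables lie in $X_j$ and whose negative variables avoid $Q_{j-1}$. The given position now yields $b_j$.

So each $X'$ arises from at most $\omega^k$ sets $X$, and each of them has $(q/(1-q))^k$ times the probability of $X'$. Summing over $X'$ gives the bound. ∎

**Tools for $\Psi$.**

**Lemma 5 (Hardest pair).** *Let $O$ be an oracle and $\emptyset\ne B\subsetneq Y\subseteq\Sigma^n$. There are an integer $\tau\ge1$, a distribution $D_0$ on $Y\setminus B$, and a distribution $D_1$ on $B$ such that:*

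1. *every $O$-circuit $C$ of size at most $\tau$ satisfies $|\Pr[C(D_1)=1]-\Pr[C(D_0)=1]|\le1/\tau$;*
2. *some $O$-circuit of size $(\tau n)^{O(1)}$ decides $B$ on $Y$, with an absolute constant in the exponent.*

*Proof.* Let $\tau$ be maximal such that some pair satisfies statement 1. The maximum exists, since $\tau=1$ is possible and some circuit decides $B$. Then every pair is distinguished with advantage more than $1/(\tau+1)$ by a circuit of size at most $\tau+1$. Close this finite set of circuits under negation.

By the minimax theorem, there is a distribution over these circuits with
$$\Pr_C[C(y_1)=1]-\Pr_C[C(y_0)=1]>1/(\tau+1)$$
for all $y_1\in B$ and $y_0\in Y\setminus B$. By Hoeffding's inequality and a union bound over $Y$, a threshold of $O(\tau^2n)$ suitable samples decides $B$ on $Y$. ∎

**Goals of the constructions.**

**Definition 6 (Desired properties).**

- **P1.** For every $e$, either $A_e^\Phi\ne Z^\Phi$, or every $e$-stage of $\Phi$ reduces $K^\Phi$ to $B_e^\Phi$.
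- **P2.** For every $k\geq1$, $L_{k+3}^\Phi\notin\Sigma_k^{p,\Phi}$.
- **P3.** If $B_e^\Psi$ is nontrivial, then all but finitely many $e$-stages of $\Psi$ reduce $A_e^\Psi$ to $B_e^\Psi$.
- **P4.** $\widehat K^\Psi\in\mathrm{NP}^\Psi$.
- **P5.** For some $\varepsilon>0$, a set in $\mathrm{NP}^\Psi$ requires $\Psi$-circuits of size $2^{n^\varepsilon}$ at all large lengths $n$.

**Lemma 7.** *(i) P1 and P2 imply that relative to $\Phi$, PH is infinite and $\mathsf{COMP}$ fails. (ii) P3, P4, and P5 imply that relative to $\Psi$, $\mathrm P\ne\mathrm{NP}=\mathrm{PSPACE}$ and $\mathsf{RED}$ fails.*

*Proof.* To (i): By P2, no level of $\mathrm{PH}^\Phi$ contains all of $\mathrm{PH}^\Phi$. If $B$ is Turing-complete for $\mathrm{NP}^\Phi$, then $(Z^\Phi,B)=(A_e^\Phi,B_e^\Phi)$ for some $e$. By P1 and Lemma 2, $K^\Phi\le_m^{p,\Phi}B$.

To (ii): P4 gives the equality and P5 the inequality. By P3 and Lemma 2, $\mathsf{RED}$ fails. ∎

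## 3 Oracle Construction for the Completeness Notions

We first sketch the idea. Suppose $M_e$ correctly decides whether a group meets the oracle. It rejects if the group is empty, and it accepts once we add any single word. So many of these words turn the same negative query $y$ into a positive one. Among them we find many whose accepting paths avoid each other. We use these words to represent the paths of $N_0(x)$, which makes $y$ equivalent to $x\in K$, and we store $y$ in a table.

The danger is that $y$ depends on other parts of the oracle, so that the table could reveal enough to collapse PH. We therefore first fix most variables at random, until $y$ no longer depends on the remaining ones. Enough variables stay free for later stages.

**States.** At any time, each variable is *free*, *fixed* to 0 or 1, or *linked*. A variable of stage $s$ can be linked to a pair $(x,\pi)$ with $|x|\le\ell_s/4$ and $\pi\in\Sigma^{\ell_s/4}$. Only free variables ever change their status.

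For a set $\beta$ of free variables, let $O_\beta$ consist of:

- the elements of $\beta$ and the variables fixed to 1;
- the table words stored so far;
- each variable linked to some $(x,\pi)$ such that $N_0^{O_\beta}(x)$ accepts when its guesses are read from $\pi$.

A linked variable depends only on shorter words, so $O_\beta$ is well-defined by induction on the length.

Some groups are called *live*. Initially all variables are free and all groups are live. We maintain the following invariant at the start of every stage $s$.

> **I($s$).** No variable of an earlier stage is free. For every active stage $s'\ge s$, all its free variables lie in live groups, and every variable of a live group is free or fixed to 0. Stage $s'$ has at least $n_s^{-7}2^{\ell_{s'}}$ live groups, and each cell of a live group has at least $n_s^{-7}2^{\ell_{s'}}$ free variables.

**Notation for an $e$-stage $s$.** Write $n=n_s$ and $\ell=\ell_s$. An active stage $s'\ge s$ is *visible* if $\ell_{s'}\le n$. By M2 there are finitely many visible stages, and $s$ is one of them. Let $V$ be the set of their free variables. For $\beta\subseteq V$, let $\mathrm{Comp}(r,\beta)$ be the computation of $M_e$ on $\langle0^s,r\rangle$ with the oracles $O_\beta$ and $B_e^{O_\beta}$.

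Let $X\subseteq V$, and let $\mathcal S$ be a set of live groups of visible stages. To *thin out to $(X,\mathcal S)$* means to fix $V\setminus X$ to 0, to fix $X\setminus\bigcup\mathcal S$ to 1, and to let only the groups in $\mathcal S$ remain live in the visible stages.

**Procedure for an $e$-stage $s$.**

1. Choose $X$ and the sets $Q(r,J)$ as in Claim 11.
2. Suppose there are a live group $G_r$ of stage $s$ and a set $J\subseteq X\cap G_r$ with $|J|\le1$ on which $M_e$ errs. That is, $\mathrm{Comp}(r,(X\setminus G_r)\cup J)$ accepts if and only if $J=\emptyset$. Then let $\mathcal S$ consist of the live groups of visible stages that are disjoint from $Q(r,J)$. Thin out to $(X,\mathcal S)$ and fix $J$ to 1.
3. Otherwise choose $\mathcal S$, $R$, $y_r$, and $W_r$ as in Claim 12, and thin out to $(X,\mathcal S)$. Choose an injection $x\mapsto r(x)$ from $\Sigma^{\le\ell/4}$ to $R$. For each $x$, link the variables in $W_{r(x)}$ bijectively to the pairs $(x,\pi)$ with $\pi\in\Sigma^{\ell/4}$. Store the function $x\mapsto y_{r(x)}$.
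4. Fix the remaining free variables of stage $s$ to 0.

Let $S_3,S_4,\dots$ list all $\Sigma_k^p$ oracle machines for all $k\ge1$, each infinitely often. Each consists of $k$ alternating quantifiers and a deterministic polynomial-time predicate.

**Procedure for a PH-stage $s=5^j$.** Let $S_j$ have $k$ quantifiers, and choose a live group $G_r$ of stage $s$. Suppose that $S_j$ takes at most $n_s$ steps on $\langle0^s,r\rangle$, and that the free variables of stage $s$ can be fixed such that $S_j^{O_\beta}$ and $L_{k+3}^{O_\beta}$ disagree on $\langle0^s,r\rangle$ for every set $\beta$ of remaining free variables. Then fix them in this way. Otherwise fix them all to 0.

**Definition 8 (Oracle construction).** Treat the active stages in increasing order by these procedures. In the limit no variable is free. Let $\Phi$ be the set $O_\emptyset$ of the limit state, which includes all tables.

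The tables of the stages $s'\geq s$ consist of words longer than $n_s$. Induction on the length therefore gives the following.

**Observation 9.** *Consider the state at the start of stage $s$, and let $\beta$ be the set of free variables that belong to $\Phi$. Then $\Phi$ and $O_\beta$ agree on $\Sigma^{\le n_s}$.*

It remains to justify steps 1 and 3 and to verify the invariant. Claims 11 and 12 assume I($s$).

**Claim 10.** *In every state and for every word $z$, the predicate $z\in O_\beta$ has a decision tree of depth at most $|z|^2$. The tree reads only free variables of length at most $|z|$.*

*Proof.* Only linked variables need an argument. We show by induction on $\ell_s$ that a linked variable of stage $s$ has a tree of depth at most $\ell_s^2$. Its path of $N_0$ asks at most $\ell_s/4$ words, each of length at most $\ell_s/4$. Any variable among them belongs to a stage $s'$ with $\ell_{s'}<\ell_s$. Both numbers have the form $n_a$, so $\ell_{s'}^2\le\ell_s$. Hence each query is answered by a tree of depth at most $\ell_s$, and we compose these trees. ∎

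By M1 and Claim 10, $\mathrm{Comp}(r,\beta)$ makes fewer than $n$ queries. The answer to a query to the first oracle has a decision tree of depth at most $n^2$ over $V$. The answer to a query $y$ to the second oracle is a disjunction over the paths of $N_e(y)$. So each of the at most $2^{n+1}$ possible queries is answered by a DNF of width at most $n^3$ over $V$. We fix one such DNF for each query.

**Claim 11 (Step 1 can be performed).** *There is a set $X\subseteq V$ with the following properties.*

*(a) Each cell of each live group of a visible stage $s'$ contains at least $n^{-14}2^{\ell_{s'}}$ elements of $X$.*

*(b) For each live group $G_r$ of stage $s$ and each $J\subseteq V\cap G_r$ with $|J|\le1$, there is a set $Q(r,J)\subseteq X\setminus G_r$ of size at most $3n^5$ such that $\mathrm{Comp}(r,\gamma\cup J)$ has the same queries and answers for all $\gamma$ with $Q(r,J)\subseteq\gamma\subseteq X\setminus G_r$.*

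*Proof.* Put each element of $V$ into $X$ independently with probability $q=n^{-6}$.

To (a): Write $\ell'=\ell_{s'}$. A cell receives at least $n^{-13}2^{\ell'}$ elements in expectation. By Chernoff's bound and M2, it receives fewer than half as many with probability at most $\exp(-2^{\ell'/2})$. Stage $s'$ has $2^{2\ell'}$ cells, and $\ell'\ge80\cdot2^{s'}$. So the total failure probability is below $1/4$.

To (b): For each query DNF, each $r$, and each $J$, substitute 1 for $J$ and 0 for $G_r\setminus J$. This gives at most $2^{n+1}2^\ell(2^{2\ell}+1)\le2^{2n}$ DNFs. Apply Lemma 4 with $\omega=n^3$ and $k=3n$. With probability at least $1-2^{2n}2^{-3n}$, each of these DNFs has an anchor of size at most $3n^4$ in the corresponding set $X\setminus G_r$.

Fix an $X$ for which both events occur. Let $Q(r,J)$ be the union of the anchors of the queries made by $\mathrm{Comp}(r,(X\setminus G_r)\cup J)$. Statement (b) follows by induction along this computation. ∎

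**Claim 12 (Step 3 can be performed).** *Suppose the condition in step 2 fails. Then there are*

- *a set $\mathcal S$ of live groups of visible stages, with at least $n^{-14}2^{\ell_{s'}}$ groups from each visible stage $s'$,*
- *a set $R$ of $2^{\ell/4+1}$ indices of groups of stage $s$ in $\mathcal S$, and*
- *for each $r\in R$, a word $y_r$ with $|y_r|\le p_e(\ell^2)$ and a set $W_r\subseteq X\cap G_r$ with $|W_r|=2^{\ell/4}$,*

*such that for all $r\in R$ and all $\beta$ with $X\setminus\bigcup\mathcal S\subseteq\beta\subseteq X$ and $\beta\cap G_r\subseteq W_r$,*
$$y_r\in B_e^{O_\beta}\iff\beta\cap W_r\neq\emptyset.\tag{1}$$

*Proof.* Let $G_r$ be a live group of stage $s$, and put $\beta_r=X\setminus G_r$. By assumption, $\mathrm{Comp}(r,\beta_r)$ rejects and $\mathrm{Comp}(r,\beta_r\cup\{u\})$ accepts for every $u\in X\cap G_r$. The group has $2^\ell$ cells, so Claim 11(a) and M2 give $|X\cap G_r|\ge2^\ell$.

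*Finding the query.* Consider $\mathrm{Comp}(r,\beta_r)$. For each query to the first oracle, mark the variables read by its decision tree. For each positively answered query to the second oracle, mark the variables of one satisfied term. At most $n^4$ variables are marked.

Adding an unmarked $u\in X\cap G_r$ preserves all these answers, but changes the output. So it turns some negatively answered query to the second oracle into a positive one. By the pigeonhole principle, one such query $y_r$ serves at least $(2^\ell-n^4)/n\ge2^\ell/(2n)$ variables $u$. For each of them, choose a term $T_u$ of the DNF of $y_r$ that is satisfied by $\beta_r\cup\{u\}$.

*Making the terms avoid each other.* Draw an arc from $u$ to $u'$ if $u'$ occurs negatively in $T_u$. There are no loops, and all out-degrees are at most $n^3$. Every induced subgraph thus has a vertex with at most $2n^3$ neighbors. Greedy selection gives an independent set containing at least a $1/(2n^3+1)$ fraction of the vertices. By M2, we can take an independent set $U_r$ of size $2^{\ell/4+1}$.

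*Choosing the groups.* Put each live group of each visible stage into $\mathcal S$ independently with probability $q=n^{-6}$. Call $u\in U_r$ *lost* if a positive variable of $T_u$ lies in a group of $\mathcal S$ other than $G_r$. Call $r$ *spoiled* if $Q(r,\emptyset)$ meets a group of $\mathcal S$, or if more than half of $U_r$ is lost. By a union bound and Markov's inequality, $r$ is spoiled with probability at most $3n^5q+2n^3q\le5/n$. This event is independent of whether $G_r\in\mathcal S$.

Let stage $s$ have $\lambda$ live groups. By Markov's inequality, with probability at least $1-20/n$, at most $q\lambda/4$ of them are both selected and spoiled. By Chernoff's bound as in Claim 11, with probability at least $3/4$, every visible stage has at least a $q/2$ fraction of its live groups selected. Fix an $\mathcal S$ with both properties.

By I($s$), this $\mathcal S$ contains enough groups from every visible stage. Moreover, at least $q\lambda/4\ge n^{-13}2^\ell/4\ge2^{\ell/4+1}$ groups of stage $s$ are selected and not spoiled. Choose $R$ among their indices. For $r\in R$, let $W_r$ consist of $2^{\ell/4}$ elements of $U_r$ that are not lost.

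*Verifying (1).* If $\beta\cap W_r=\emptyset$, then $Q(r,\emptyset)\subseteq\beta\subseteq X\setminus G_r$. By Claim 11(b), $y_r$ is still answered negatively.

Now let $u\in\beta\cap W_r$. The positive variables of $T_u$ other than $u$ lie in $X\setminus\bigcup\mathcal S$, hence in $\beta$. Each negative variable of $T_u$ lies outside $X$ or in $G_r$. In the first case it is not in $\beta$. In the second case it is not in $W_r$, by independence, and so again it is not in $\beta$. Thus $\beta$ satisfies $T_u$. ∎

**Claim 13.** *I($s$) holds for every stage $s$.*

*Proof.* It holds initially. Every procedure leaves no variable of its own stage free. Variables of later stages change only through thinning, which fixes no variable of a remaining live group to 1. The required fraction in I($s+1$) is $n_{s+1}^{-7}=n^{-14}$. Claim 11(a) gives this bound for the cells, and Claim 12 gives it for the groups in step 3. In step 2, at most $3n^5$ groups are removed, and $n^{-7}2^{\ell_{s'}}-3n^5\ge n^{-14}2^{\ell_{s'}}$ by M2. ∎

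**Proving the properties.**

**Lemma 14.** *The oracle $\Phi$ satisfies P1.*

*Proof.* Let $s$ be an $e$-stage, and let $\beta=\Phi\cap V$. By Observation 9 and Claim 10, $\Phi$ and $O_\beta$ agree on $\Sigma^{\le n_s}$. By M1, all computations considered in this stage are the same relative to both.

Suppose step 2 applies. Then $\beta\cap G_r=J$ and $Q(r,J)\subseteq\beta\setminus G_r\subseteq X\setminus G_r$. By Claim 11(b), $\langle0^s,r\rangle\in A_e^\Phi$ if and only if $J=\emptyset$. As $G_r$ was live, $\Phi\cap G_r=J$. So $\langle0^s,r\rangle\in Z^\Phi$ if and only if $J\ne\emptyset$. Hence $A_e^\Phi\ne Z^\Phi$.

Suppose step 3 applies. Then $\beta$ satisfies the conditions of Claim 12 for every $r\in R$. By the choice of the links, $\beta$ meets $W_{r(x)}$ if and only if $N_0^\Phi(x)$ has an accepting path. By (1), $x\in K^\Phi\Leftrightarrow y_{r(x)}\in B_e^\Phi$. So the stage reduces $K^\Phi$ to $B_e^\Phi$. ∎

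**Lemma 15.** *The oracle $\Phi$ satisfies P2.*

*Proof.* Let $S$ be a $\Sigma_k^p$ oracle machine and $d=k+3$. Take a large $j$ with $S_j=S$, and let $s=5^j$. The running time $t$ of $S$ on $\langle0^s,r\rangle$ is polynomial in $\ell_s=n_{s/5}$, so $t<n_{\lceil s/2\rceil}$. Every active stage $s'>s$ has $\ell_{s'}\ge n_{\lceil s/2\rceil}$. By Claim 10, the computation therefore depends only on free variables of stage $s$.

Keep one free variable in each cell of the live group $G_r$, and set all other free variables of stage $s$ to 0. As a function of the kept variables, $\langle0^s,r\rangle\in L_d^{O_\beta}$ is $\mathrm{Sip}_{d,N}$ with $N=2^{\lfloor\ell_s/d\rfloor}$.

By Claim 10, for any values of its quantified words, the predicate of $S$ has a decision tree of depth at most $t^3$. So the acceptance of $S$ is computed by a circuit of depth $k+2=d-1$ and size $2^{O(t^3)}$. For large $j$, this is below the bound of Theorem 1. Hence the two functions differ on some assignment, and the procedure fixes the variables so that $S$ errs. By Observation 9, $S^\Phi$ does not accept $L_d^\Phi$. ∎

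## 4 Oracle Construction for the Reducibilities

Now we must handle all sets $B\in\mathrm{NP}$, including those of intermediate complexity. Given $A\le_T^pB$, we map each $x\in A$ to a sample from $D_1$ and each $x\notin A$ to a sample from $D_0$, where $(D_0,D_1)$ is a hardest pair for $B$. A circuit that is small compared to $\tau$ cannot tell the samples apart. A larger circuit can, up to a polynomial increase in size, compute $B$ and hence $A$ by itself. In both cases the table can be simulated, so hard functions stay hard.

Let $\Psi_s$ be the set of words added before stage $s$, with $\Psi_{100}=\emptyset$. Let $\mathrm{size}_s(h)$ be the minimal size of a $\Psi_s$-circuit for $h$. Each of the two procedures below defines an index set $I$, a function $b\colon I\to\{0,1\}$, and distributions $D_0,D_1$. It then adds words according to independent random *entries* $F(a)\sim D_{b(a)}$ for $a\in I$. We write $n=n_s$.

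**Procedure for an odd stage $s$.**

1. Choose $h_s\colon\Sigma^n\to\{0,1\}$ with $\mathrm{size}_s(h_s)>2^{n/3}$. Such a function exists by counting.
2. Let $I=0\Sigma^{\le n}\cup1\Sigma^n$. Let $b(0x)=1$ if and only if $x\in\widehat K^{\Psi_s}$, and let $b(1x)=h_s(x)$.
3. Let $D_0$ be concentrated on a symbol $\bot$, and let $D_1$ be uniform on $\Sigma^n$.
4. Add $\langle0^n,a,F(a)\rangle$ for all $a$ with $F(a)\ne\bot$.

**Procedure for an $e$-stage $s$.**

1. Let $Y=\Sigma^{\le p_e(\ell_s/4)}$ and $B=B_e^{\Psi_s}\cap Y$. If $B=\emptyset$ or $B=Y$, skip the stage.
2. Let $I=\Sigma^{\le\ell_s/4}$, and let $b(x)=1$ if and only if $x\in A_e^{\Psi_s}$.
3. Take $\tau,D_0,D_1$ from Lemma 5 for the oracle $\Psi_s$, encoding $y\in Y$ as $y10\cdots0\in\Sigma^n$.
4. Store the function $F$.

**Definition 16 (Oracle construction).** Treat the stages in increasing order, skipping those that are neither odd nor $e$-stages. In each stage that is not skipped, fix an outcome of $F$ as in Claim 18. Let $\Psi=\bigcup_s\Psi_s$.

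All words added in stage $s$ are longer than $n_s$, so $\Psi$ and $\Psi_s$ agree on $\Sigma^{\le n_s}$.

**Claim 17.** *There is a constant $c\geq 1$ with the following property. Let $s$ be a stage that is not skipped, let $\sigma\ge n_s$, and let $h\colon\Sigma^m\to\{0,1\}$ with $m\le n_s$. If $\Pr_F[\mathrm{size}_{s+1}(h)\le\sigma]\ge2^{-\sigma}$, then $\mathrm{size}_s(h)\le\sigma^c$.*

*Proof.* All implicit constants are absolute. There is a single circuit $C$ of size at most $\sigma$ such that the event $\mathcal E$, that $C^{\Psi_{s+1}}$ computes $h$, has probability at least $2^{-2\sigma^2}$.

*Fixing a few entries.* Among the partial assignments $\rho$ to the entries that have positive probability, choose one that maximizes
$$\Pr[\mathcal E\mid\rho]\cdot2^{-|\rho|/(10\sigma)}.$$
Comparison with the empty assignment gives $|\rho|\le20\sigma^3$. Entries outside $\rho$ are called *fresh*. Conditioned on $\rho$, they are independent and have their original distributions.

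Fix an input $z$. Each oracle gate depends on at most one entry, so evaluating $C(z)$ reveals at most $\sigma$ fresh entries. For each possible outcome $\eta$ of this process, maximality gives $\Pr[\mathcal E\mid\rho\cup\eta]\le2^{1/10}\Pr[\mathcal E\mid\rho]$. The left side is 0 if $\eta$ leads to a wrong output. Averaging over $\eta$ yields
$$\Pr[C^{\Psi_{s+1}}(z)=h(z)\mid\rho]\ge2^{-1/10}>0.9.\tag{2}$$

It now suffices to find a distribution over $\Psi_s$-circuits of size $\sigma^{O(1)}$ that outputs $h(z)$ with probability at least $0.8$ for every $z$. Then, as in [Adl78], a majority of $O(m)$ suitable samples computes $h$. Our circuits evaluate $C$ with $\rho$ hardwired and simulate the fresh entries.

*Odd stages.* If $\sigma\ge2^{n/2}$, then $h$ trivially has a circuit of size $\sigma^3$. Otherwise treat every fresh entry as $\bot$. On input $z$, this simulated evaluation asks at most $\sigma$ words that belong to fresh entries. Each of them is in $\Psi_{s+1}$ with probability at most $2^{-n}$. So the real evaluation differs from the simulated one with probability at most $\sigma2^{-n}<0.1$, and (2) gives the required bound.

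*$e$-stages.* Consider circuits that answer the $i$-th distinct fresh entry requested by the $i$-th word of a list of length $\sigma$, and that repeat their answers on repeated requests. Choose an absolute constant $c_1\geq2$ such that these circuits have size at most $\sigma^{c_1}$, also when one word of the list is an input.

Suppose first that $\tau<\sigma^{c_1}$. By Lemma 5(2), $B$ has a $\Psi_s$-circuit of size $\sigma^{O(1)}$. So has $b$, because $M_e$ has a description of length $O(n)$, takes fewer than $n$ steps, and asks its second oracle only about words in $Y$. Hardwire $\sigma$ independent samples from each of $D_0$ and $D_1$. Answer the $i$-th fresh entry $a$ by the $i$-th sample from $D_{b(a)}$. This reproduces the distribution in (2) exactly.

Suppose now that $\tau\ge\sigma^{c_1}$. Hardwire $\sigma$ independent samples from $D_0$ and use them for all fresh entries. To bound the error, fix $z$. Let $H_i$ be the experiment in which the first $i$ fresh entries $a$ are drawn from $D_{b(a)}$ and all later ones from $D_0$. Then $H_0$ is the simulation, and $H_\sigma$ is the experiment in (2).

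To compare $H_{i-1}$ with $H_i$, fix all samples except the $i$-th. This determines the first $i-1$ answers, the index $a$ of the $i$-th fresh entry if there is one, and the list of later answers. If there is no such $a$, or if $b(a)=0$, the experiments agree. Otherwise the output is a function of the $i$-th answer, computed by a $\Psi_s$-circuit of size at most $\sigma^{c_1}\le\tau$. By Lemma 5(1), the acceptance probabilities differ by at most $1/\tau$. So the total error is at most $\sigma/\tau<0.1$, and (2) again gives the required bound. ∎

**Claim 18 (The entries can be chosen).** *Some outcome of $F$ satisfies, for all odd stages $t\le s$ and all $\sigma\ge n_s$,*
$$\mathrm{size}_{s+1}(h_t)\le\sigma\ \Longrightarrow\ \mathrm{size}_s(h_t)\le\sigma^c.\tag{3}$$

*Proof.* Let $\sigma_t$ be the largest integer with $\sigma_t^c<\mathrm{size}_s(h_t)$. Implication (3) can fail for $t$ only if $\sigma_t\ge n_s$ and $\mathrm{size}_{s+1}(h_t)\le\sigma_t$. By Claim 17, this has probability less than $2^{-n_s}$. There are fewer than $s$ values of $t$, so a union bound finishes the proof. ∎

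In skipped stages, (3) holds trivially.

**Proving the properties.**

**Lemma 19.** *The oracle $\Psi$ satisfies P3, P4, and P5.*

*Proof.* To P3: By M1, the sets $A_e$ and $B_e$ are the same relative to $\Psi_s$ and $\Psi$ on all words considered in an $e$-stage $s$. If $B_e^\Psi$ is nontrivial, only finitely many $e$-stages are skipped. In every other one, $F(x)$ lies in the support of $D_{b(x)}$. Hence $x\in A_e^\Psi\Leftrightarrow F(x)\in B_e^\Psi$.

To P4: Given $x$, let $s$ be the first odd stage with $n_s\ge|x|$. Then $n_s$ is polynomial in $|x|$. The sets $\widehat K^\Psi$ and $\widehat K^{\Psi_s}$ agree on $x$. So $x\in\widehat K^\Psi$ if and only if $\langle0^{n_s},0x,w\rangle\in\Psi$ for some $w\in\Sigma^{n_s}$.

To P5: Let $t$ be an odd stage, and let $j$ be maximal with $(2c)^j\le\sqrt{n_t}$. Suppose $h_t$ has a $\Psi$-circuit of size at most $n_{t+j}=n_t^{2^j}$. This circuit only asks words of length at most $n_{t+j}$, so it also works relative to $\Psi_{t+j}$. Applying (3) for $s=t+j-1,\dots,t$ gives
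$$\mathrm{size}_t(h_t)\le n_t^{(2c)^j}\le n_t^{\sqrt{n_t}}<2^{n_t/3},$$
which contradicts the choice of $h_t$. With $\delta=1/(2\log_2(2c))$ we have $2^j\ge n_t^\delta/2$. So $h_t$ requires $\Psi$-circuits of size more than $2^{n_t^\delta}$.

For long $x$, let $t$ be the last odd stage with $n_t\le|x|$, and let $x'$ be the prefix of $x$ of length $n_t$. The set of all such $x$ with $h_t(x')=1$ is in $\mathrm{NP}^\Psi$, with the words $\langle0^{n_t},1x',w\rangle$ as witnesses. Since $n_t>|x|^{1/4}$, this set satisfies P5 for any $\varepsilon<\delta/4$. ∎

## 5 Separating the Reducibilities

The next theorem shows that PH collapses relative to every oracle against $\mathsf{RED}$.

**Theorem 20.** *If $\mathrm{NP}\not\subseteq\mathrm{coNP/poly}$, then there are Turing-equivalent nontrivial sets $A,B\in\mathrm{NP}$ with $A\not\le_m^pB$. This also holds relative to every oracle.*

*Proof.* We omit the oracle, which all machines and circuits below may use. Let $\nu(m)$ be the minimal size of a nondeterministic circuit for $\Sigma^m\setminus K$. The function $\nu$ is computable, and by assumption it is not polynomially bounded.

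*The sets.* Let $m_0=1$, and let $m_j$ be the least $m>m_{j-1}$ with $\nu(m)>m^{j^2}$. Fix an algorithm that prints $m_1,m_2,\dots$ in unary. Let $\kappa(m)$ be one plus the number of terms it completes in fewer than $m$ steps. Then $\kappa$ is nondecreasing, unbounded, and computable in time polynomial in $m$. Moreover, $\kappa(m_j)\le j$. Define
$$\mathrm{pad}(x)=\langle x,0^{|x|^{\kappa(|x|)}}\rangle,\qquad B=\mathrm{pad}(K),\qquad A=\{\langle y_1,\dots,y_t\rangle\mid\text{some }y_i\in B\}.$$
The range of $\mathrm{pad}$ is in P. So $A$ and $B$ are in NP, and they are nontrivial and Turing-equivalent.

*A reduction would compress.* Assume that $f$ reduces $A$ to $B$ in time $p_a$ for some $a\geq1$. Let $m$ be large and $t=m^{\kappa(m)}$. For $\bar x=(x_1,\dots,x_t)\in(\Sigma^m)^t$, let $g(\bar x)=x'$ if
$$f(\langle\mathrm{pad}(x_1),\dots,\mathrm{pad}(x_t)\rangle)=\mathrm{pad}(x'),$$
and let $g(\bar x)=\bot\notin K$ if there is no such $x'$. Then $g(\bar x)\in K$ if and only if some $x_i\in K$.

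The argument of $f$ has length at most $t^3$, so its value has length at most $t^{4a}$. This forces $|x'|\le m^{4a}$, since otherwise $|x'|^{\kappa(|x'|)}>m^{4a\kappa(m)}=t^{4a}$. For large $m$ we have $\kappa(m)>4a$. Hence $g$ takes at most $2^{m^{4a}+1}\le2^t$ values.

*The covering argument of [FS11].* Let $\emptyset\ne U\subseteq\Sigma^m\setminus K$. Some value of $g$ has at least $(|U|/2)^t$ preimages in $U^t$. This value is not in $K$, and at least half of the words in $U$ occur in its preimages. Start with $U=\Sigma^m\setminus K$, remove these words, and repeat. We obtain a list of at most $m+1$ values outside $K$ such that every $x\in\Sigma^m\setminus K$ occurs in a preimage of one of them. No $x\in K$ occurs in such a preimage.

A nondeterministic circuit can therefore recognize $\Sigma^m\setminus K$ by guessing a tuple that contains its input and checking that $g$ maps the tuple into the list. Thus $\nu(m)\le t^{a'}=m^{a'\kappa(m)}$ for a constant $a'$ and all large $m$. For $m=m_j$ with large $j$, this contradicts $\nu(m_j)>m_j^{j^2}\ge m_j^{j\kappa(m_j)}$. ∎

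## 6 Conclusion

The two constructions yield our main results.

**Theorem 21.** *There is an oracle $\Phi$ relative to which the polynomial hierarchy is infinite and every $\le_T^p$-complete set for NP is $\le_m^p$-complete.*

*Proof.* Combine Lemmas 7, 14, and 15. ∎

**Theorem 22.** *There is an oracle $\Psi$ relative to which $\mathrm{NP}=\mathrm{PSPACE}$, NP requires circuits of size $2^{n^\varepsilon}$ for some $\varepsilon>0$, and $A\le_T^pB$ implies $A\le_m^pB$ for all sets $A$ and all nontrivial $B\in\mathrm{NP}$.*

*Proof.* Combine Lemmas 2, 7, and 19. ∎

**Corollary 23.**

1. *Unless PH collapses to its third level, $\le_T^p$ and $\le_m^p$ differ on NP.*
2. *Relative to $\Phi$, completeness for NP is the same for all reducibilities between $\le_m^p$ and $\le_T^p$, including the truth-table reducibilities.*
3. *Relative to $\Phi$, $\mathsf{RED}$ holds and $\mathsf{COMP}$ fails.*
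4. *Relative to $\Psi$, $\mathrm P\neq\mathrm{NP}\cap\mathrm{coNP}$, and every Turing degree in $\mathrm{NP}\setminus\mathrm P$ is a single many-one degree.*
5. *Relative to $\Psi$, $\mathrm P\ne\mathrm{PSPACE}$, and every Turing-complete set for PSPACE is many-one complete.*

*Proof.* To 1: Use Theorem 20 and Yap's relativizable theorem [Yap83] that $\mathrm{NP}\subseteq\mathrm{coNP/poly}$ implies $\mathrm{PH}=\Sigma_3^p$.

To 2: This is immediate from Theorem 21.

To 3: Combine Theorem 21 with statement 1 relative to $\Phi$.

To 4 and 5: Use Theorem 22 and the closure of $\mathrm{NP}^\Psi=\mathrm{PSPACE}^\Psi$ under Turing reductions. ∎

Without oracles, it remains open whether $\mathrm P\ne\mathrm{NP}$ implies $\mathsf{RED}$ and whether an infinite PH implies $\mathsf{COMP}$. By Theorems 21 and 22, a proof of either implication must use non-relativizable methods. We also leave open whether $\mathrm{NP}\ne\mathrm{coNP}$ suffices in Theorem 20.
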